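\documentclass[a4paper,12pt]{amsart}
\usepackage{amsfonts,amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\ve}{\varepsilon}
\newcommand{\CC}{\mathcal C}
\newcommand{\FF}{\mathcal F}
\newcommand{\LL}{\mathcal L}

\begin{document}

\title[Growth rates of Thompson's groups $F(p)$]{Sharp asymptotics and two-sided bounds for the growth rates of Thompson's groups $F(p)$}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Let $\omega_p$ be the growth rate of the generalized Thompson group $F(p)$ in its $p$ natural generators. Burillo and Guba found a lower bound $\xi_p\sim p\log_2e$ for it. We show that $\omega_p>\xi_p$ for every $p\ge3$, and we determine $\omega_p$ up to a bounded error:
$$
\omega_p=\frac p\tau-\frac{2-\tau}4\ln p+O(1),\qquad\text{where }\tau=\frac{\ln(1+\sqrt2)}{\sqrt2}.
$$
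We also prove that $\omega_p\le\frac{3+\sqrt5}6(2p-1)$ for all $p$. This answers a question of Burillo and Guba with the best possible constant.
\end{abstract}

\maketitle

\section*{Introduction}

Brown \cite{Br} placed Richard Thompson's group $F$ in an infinite family of groups $F(p)$, $p\ge2$, with $F(2)=F$. An introduction to $F$ is given in \cite{CFP}. The group $F(p)$ has natural generators $x_0,\dots,x_{p-1}$, and we write $\omega_p$ for its growth rate in these generators.

The length of an element can be read from its tree or forest diagram. See \cite{Fo,BB,Gu} for $p=2$ and \cite{FC,GR} for general $p$. Counting the elements of a given length has proved harder. Burillo \cite{Bu} counted the positive elements of $F$. Guba \cite{Gu} used the regular normal forms of \cite{GS2} to show that $\omega_2\ge(3+\sqrt5)/2$. Elder, Fusy and Rechnitzer \cite{EFR} obtained $\omega_2\le2.62167\ldots$ by computer and conjectured that Guba's bound is exact.

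Burillo and Guba \cite[Theorem 6.1]{BG} extended Guba's bound to the whole family. They proved that $\omega_p\ge\xi_p$, where $\xi_p>1$ satisfies $(2\xi-1)(\xi-1)^{p-1}=\xi^p$, and that
$$
\xi_p=(p-1/2)\log_2e+1/2+o(1),\qquad\log_2e=1.4426\ldots
$$
They also asked for a constant $c<1$ such that $\omega_p\le c(2p-1)$. We know of no later progress on either bound for $p\ge3$.

In view of the case $p=2$, one might expect that $\omega_p=\xi_p$ for all $p$. We show that this fails for every $p\ge3$ (Theorem \ref{lower}). Our main result, Theorem \ref{main}, gives the true growth rate up to a bounded additive error:
$$
\omega_p=\frac p\tau-\frac{2-\tau}4\ln p+O(1),\qquad\tau=\frac{\ln(1+\sqrt2)}{\sqrt2}.
$$
Here $1/\tau=1.6045\ldots$ and $(2-\tau)/4=0.3441\ldots$ We also give explicit upper and lower bounds for each $p$. For $p=2$ they coincide, at the value conjectured in \cite{EFR}. They show that the least constant in the question of Burillo and Guba is $c=(3+\sqrt5)/6$ (Corollary \ref{const}). For $p\ge3$ we do not obtain the exact value of $\omega_p$.

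The proofs use no length formula. We regard positive letters as opening brackets and negative letters as closing brackets. A subword enclosed by a matching pair of letters, taken together with that pair, commutes with every generator whose subscript exceeds both subscripts of the pair. This accounts for the term $p/\tau$. The logarithmic term comes from the fact that $x_i^{-1}x_jx_i$ is the same element for all $i<j$. All other relations together affect the growth rate by a bounded amount.

Section \ref{prel} fixes the notation and recalls the facts we need. In Section \ref{forb} we list the subwords that can be removed by rewriting, and in Section \ref{fixed} we derive the bounds for fixed $p$. Section \ref{dist} exhibits a large set of words that represent distinct elements. These words are products of blocks, which we count in Section \ref{blocks}. The asymptotic formula is proved in Section \ref{asym}.

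\section{Preliminaries}
\label{prel}

We use the presentation
$$
F(p)=\langle\,x_i\ (i\ge0)\mid x_jx_i=x_ix_{j+p-1}\ (i<j)\,\rangle.
$$
Unless stated otherwise, a \emph{word} is a word in the letters $x_i^{\pm1}$ with $0\le i<p$. Subwords consist of consecutive letters, and $\ve$ stands for $\pm1$. Let $\ell(g)$ be the least length of a word representing $g$. The growth rate $\omega_p$ is the reciprocal of the radius of convergence of
$$
\Sigma_p(t)=\sum_{g\in F(p)}t^{\ell(g)}.
$$
We always take $0<t<1$. The \emph{weight} of a set $X$ of words is $X(t)=\sum_{w\in X}t^{|w|}$.

Match the letters of a word as brackets, with positive letters opening and negative letters closing, regardless of subscripts. A \emph{Dyck word} is a word, possibly empty, in which all letters are matched. Every word has a unique factorization
\begin{equation}\label{fact}
v_0\,(x_{k_1}^{-1}v_1)\cdots(x_{k_r}^{-1}v_r)\,(x_{i_1}v'_1)\cdots(x_{i_s}v'_s)
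\end{equation}
in which all $v_j$ and $v'_j$ are Dyck words. We call the word \emph{closed} if $s=0$. Equivalently, the total exponent sum of every suffix is at most $0$. We call a word \emph{forward} if the exponent sum of $x_0$ in every prefix is at most $0$.

The following normal form will be used only for Theorem \ref{lower}.

\begin{thm}[{\cite[Theorem 5.4]{BG}}]
\label{nf}
Let $\LL_p$ be the set of freely reduced words with no subwords
\begin{align*}
&x_a^\ve x_0^mx_b,\quad x_a^\ve x_0^{m+1}x_b^{-1}&&(1\le b<a,\ m\ge0),\\
&x_a^\ve x_0^{m+1}x_b,\quad x_a^\ve x_0^{m+2}x_b^{-1}&&(1\le a\le b,\ m\ge0).
\end{align*}
Every element of $F(p)$ is represented by exactly one word of $\LL_p$.
\end{thm}

We also need diagrams over the semigroup presentation $\langle x\mid x=x^p\rangle$, in the sense of \cite{GS1}. To build the diagram of a word, start with a long path of \emph{initial edges} and attach one cell below the current bottom path for each letter. At every moment the edges of the bottom path are numbered $0,1,2,\dots$ from the left. The cell of $x_i$ has edge $i$ as its top and $p$ new edges as its bottom. The cell of $x_i^{-1}$ has edges $i,\dots,i+p-1$ as its top and one new edge as its bottom. An edge is a top edge of at most one cell.

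A \emph{dipole} is a pair of cells of opposite signs such that the bottom of one is the top of the other. By Kilibarda's theorem \cite[Theorem 3.17]{GS1}, two diagrams without dipoles that are related by insertions and removals of dipoles are equal. The two sides of a defining relation of $F(p)$ give the same diagram, and a pair $x_i^\ve x_i^{-\ve}$ gives a dipole. So, for a long enough initial path, we have the following.

\begin{lem}
\label{kil}
If two words are equal in $F(p)$ and their diagrams have no dipoles, then these diagrams are equal.
\end{lem}

Finally, the constant $\tau$ will arise as $\varphi(1)$, where
$$
\varphi(g)=\int_0^g\frac{dy}{1+g^2-y^2}=\frac{\ln(g+\sqrt{1+g^2})}{\sqrt{1+g^2}}.
$$
The next lemma compares this integral with a recurrence.

\begin{lem}
\label{euler}
Let $g,s>0$ satisfy $s(p+g^2/2)\le\varphi(g)$, and put $f(y)=1+g^2-y^2$. Suppose that $H_0=0$ and that $0\le H_{j+1}-H_j\le sf(H_j)$ whenever $0\le H_j\le g$. Then $H_0\le H_1\le\dots\le H_p\le g$.
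\end{lem}

\begin{proof}
Otherwise let $m\le p$ be the first index with $H_m>g$, and replace $H_m$ by $g$. On $[0,g]$ the function $1/f$ is convex and $f\ge1$. Hence, for $j<m$,
$$
\int_{H_j}^{H_{j+1}}\frac{dy}{f(y)}\le\frac s2\left(1+\frac{f(H_j)}{f(H_{j+1})}\right)\le s+\frac s2\bigl(f(H_j)-f(H_{j+1})\bigr).
$$
The first inequality is strict for $j=m-1$. Summing gives $\varphi(g)<s(m+g^2/2)$, a contradiction.
\end{proof}

\section{Forbidden subwords}
\label{forb}

\begin{lem}
\label{comm}
Let $v$ be a Dyck word. In $F(p)$,
\begin{enumerate}
\item[(a)] $v$ commutes with $x_n$ for all $n\ge p$;
\item[(b)] $x_ivx_k^{-1}$ commutes with $x_j$ for all $j>\max(i,k)$.
\end{enumerate}
\end{lem}

\begin{proof}
For a given $v$, statement (a) implies (b), since $j+p-1\ge p$ and so
$$
x_jx_ivx_k^{-1}=x_ix_{j+p-1}vx_k^{-1}=x_ivx_{j+p-1}x_k^{-1}=x_ivx_k^{-1}x_j.
$$
A nonempty Dyck word is a product of words $x_iv'x_k^{-1}$, where $i,k<p$ and $v'$ is a shorter Dyck word. So (a) follows by induction on the length.
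\end{proof}

The following words are called \emph{forbidden}, of types 1--4:
\begin{enumerate}
\item $x_i^\ve x_i^{-\ve}$;
\item $x_j^\ve x_ivx_k^{-1}$, where $v$ is a Dyck word and $i,k<j$;
\item $x_i^{-1}wx_i$, where $i\ge1$ and all subscripts in $w$ exceed $i$;
\item $x_0^{-1}wx_0v$, where $w$ is a forward word in which $x_0$ has exponent sum $0$, and $v$ is a nonempty Dyck word.
\end{enumerate}
Let $\CC$ and $\FF$ be the sets of closed words and of forward words, respectively, that have no forbidden subwords.

The next proof uses two standard devices. One is lexicographic rewriting, as for partially commuting letters \cite{AK}. The other is cutting a path at an extreme point, as for self-avoiding walks \cite{HW}.

\begin{lem}
\label{cut}
If $\CC(t)<\infty$ or $\FF(t)<\infty$, then $\omega_p\le1/t$.
\end{lem}

\begin{proof}
Replace forbidden subwords of the four types by, respectively,
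$$
1,\qquad x_ivx_k^{-1}x_j^\ve,\qquad x_0^{-1}wx_0,\qquad vx_0^{-1}wx_0.
$$
This does not change the element represented. For type 2 this is Lemma \ref{comm}(b). For type 3, both conjugations raise all subscripts in $w$ by $p-1$. For type 4, the word $x_0^{-1}wx_0$ equals a product of elements $x_0^{-d}x_j^\ve x_0^d=x_{j+d(p-1)}^\ve$ with $d,j\ge1$, so Lemma \ref{comm}(a) applies.

Order the letters by $x_0<\dots<x_{p-1}<x_0^{-1}<\dots<x_{p-1}^{-1}$. Each replacement either shortens the word, or keeps its length and decreases it lexicographically. So the process stops.

A closed word stays closed, because a replacement deletes a cancelling pair, moves a Dyck subword, or leaves all signs unchanged. A forward word stays forward. Indeed, in the sequence of its letters $x_0^{\pm1}$, a replacement can only delete a cancelling pair, insert $x_0^{-1}x_0$, or move a forward subword of exponent sum $0$.

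Now take a geodesic word for $g$. Cut it as $w_1w_2$ so that the total exponent sum of $w_1$ is minimal. Then $w_1$ and $w_2^{-1}$ are closed. Rewriting them gives $g=u_1u_2^{-1}$ with $u_1,u_2\in\CC$ and $|u_1|+|u_2|=\ell(g)$. Hence $\Sigma_p(t)\le\CC(t)^2$. If we cut instead so that the exponent sum of $x_0$ in $w_1$ is maximal, then $w_1^{-1}$ and $w_2$ are forward. Hence $\Sigma_p(t)\le\FF(t)^2$.
\end{proof}

\section{Upper and lower bounds for fixed $p$}
\label{fixed}

We begin with the upper bound. Put $H_0=0$ and
\begin{equation}\label{H}
H_1=\frac{2t}{1+t},\qquad H_{j+1}=H_j+\frac t{1+t}\bigl(2-H_j^2-t(1-H_j)^2\bigr)\quad(j\ge1).
\end{equation}
Assume that $H_1,\dots,H_p\le1$. We will show that $\FF(t')<\infty$ for all $t'<t$.

In a forward word, each letter $x_0$ ends a subword $x_0^{-1}wx_0$ with $w$ as in type 4. So every subword of a word in $\FF$ has the following property: it has no subwords of types 1 and 2, and no letter $x_0$ in it is followed by a nonempty Dyck word. Let $d_j$ and $e_j$ be the weights of the sets of Dyck words $v$ such that $x_j^{-1}v$ and $x_jv$, respectively, have this property.

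We have $e_0=1$. A nonempty Dyck word is uniquely of the form $x_iv'x_k^{-1}v''$ with Dyck words $v'$, $v''$. Therefore
\begin{align}
e_j&\le1+t^2\sum_{\max(i,k)\ge j}(e_i-\delta_{ik})d_k&&(1\le j<p),\label{ej}\\
d_j&\le1+t^2\sum_{\max(i,k)\ge j,\ i\ne j}(e_i-\delta_{ik})d_k&&(0\le j<p),\label{dj}
\end{align}
where $\delta_{ik}$ is the Kronecker symbol. These inequalities remain true if we count only words of length at most $n+1$ on the left and at most $n$ on the right. By induction on $n$, any numbers $D_j\ge0$ and $E_j\ge1$ satisfying the reverse inequalities are upper bounds for $d_j$ and $e_j$.

To find such numbers, increase $H_p$ to $1$ and put
$$
D_j=(H_{j+1}-H_j)/t,\qquad E_0=1,\qquad E_j=(1+t)D_j\quad(j\ge1).
$$
For $1\le j<p$ we have $E_j\ge2-H_j^2-t(1-H_j)^2\ge1$. For $1\le j\le p$ we have
$$
t\sum_{k<j}D_k=H_j,\qquad t\sum_{i<j}E_i=(1+t)H_j-t,
$$
and both sums equal $1$ for $j=p$. So at the point $(D,E)$ the right side of \eqref{ej} is
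$$
2-\bigl((1+t)H_j-t\bigr)H_j-t(1-H_j)=2-H_j^2-t(1-H_j)^2\le E_j.
$$
For $i\ge1$ we have $t^2\sum_k(E_i-\delta_{ik})D_k=tE_i-t^2D_i=tD_i$. Hence the right side of \eqref{dj} is at most $E_j-tD_j=D_j$ for $j\ge1$. For $j=0$ it equals $2-H_1=D_0$.

It follows that $t\sum d_j\le1$ and $t\sum e_j\le1$. At any $t'<t$, each of the two kinds of bracketed factors in \eqref{fact} therefore has total weight less than $1$. The possible words $v_0$ have weight at most $1+t^2\sum e_id_k\le2$. Thus $\FF(t')<\infty$, and Lemma \ref{cut} gives the following.

\begin{thm}
\label{upper}
If the numbers $H_1,\dots,H_p$ defined by \eqref{H} are at most $1$, then $\omega_p\le1/t$. In particular,
$$
\omega_p\le\frac{p+1/2}\tau-1\qquad\text{for all }p\ge2.
$$
\end{thm}

The second statement follows from Lemma \ref{euler} with $g=1$ and $s=t/(1+t)=\tau/(p+1/2)$.

\begin{cor}
\label{const}
For all $p\ge2$ we have $\omega_p\le\frac{3+\sqrt5}6(2p-1)$, with equality if and only if $p=2$.
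\end{cor}

\begin{proof}
From \eqref{H} we get $H_2=t(4-t)/(1+t)$, which equals $1$ at $t=(3-\sqrt5)/2$. So $\omega_2\le(3+\sqrt5)/2$, and equality holds by \cite{Gu}.

Note that $(3+\sqrt5)/6>0.872$. For $t=0.236$ the numbers $H_1,H_2,H_3$ round to $0.3819$, $0.7187$, $0.9984$. So $\omega_3<4.24<0.872\cdot5$. For $t=0.171$ the numbers $H_1,\dots,H_4$ round to $0.2921$, $0.5591$, $0.8007$, $0.9981$. So $\omega_4<5.85<0.872\cdot7$. For $p\ge5$ we have $\omega_p<1.605(p+1/2)-1<0.872(2p-1)$.
\end{proof}

We turn to the lower bound. For $p\ge3$ many words of $\LL_p$ can be shortened by means of the identity
\begin{equation}\label{short}
x_ix_0^{-1}x_j^\ve x_0x_k^{-1}=x_j^\ve x_ix_k^{-1}\qquad(1\le i<j\le k<p).
\end{equation}
Consider a directed graph whose vertices are the letters $x_0^{-1}$ and $x_k^{\pm1}$, $1\le k<p$. Each arrow is labelled by a word and ends at the last letter of that word. For $1\le k<p$, the \emph{ordinary} arrows have the following labels and origins:
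\begin{itemize}
\item $x_0^{-1}$, one arrow from every vertex;
\item $x_k^{-1}$, from every vertex except $x_k$;
\item $x_k$, from $x_k$ and from every vertex with subscript less than $k$;
\item $x_0x_k^{-1}$, from every vertex $x_i^{\pm1}$ with $1\le i\le k$.
\end{itemize}
An ordinary arrow with label $u$ has weight $t^{|u|}$. Paths of ordinary arrows starting at $x_0^{-1}$ spell distinct words of $\LL_p$.

For all $i,j,k,\ve$ as in \eqref{short}, add an arrow from $x_i$ with label $x_0^{-1}x_j^\ve x_0x_k^{-1}$ and weight $t^2-t^4$. It has the same label as a path of three ordinary arrows, of total weight $t^4$. Occurrences of left sides of \eqref{short} in a word $w$ cannot overlap. If there are $m$ of them, then the paths from $x_0^{-1}$ that spell $w$ have total weight at most $t^{|w|-2m}$, and $w$ represents an element of length at most $|w|-2m$. By Theorem \ref{nf}, $\Sigma_p(t)$ is at least the total weight of all paths from $x_0^{-1}$.

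Define $Y_0=0$ and
\begin{equation}\label{Y}
(1-t)Y_k=Y_{k-1}+t+2t^3\sum_{i=1}^{k-1}(k-i)(t+Y_{i-1})\qquad(k\ge1).
\end{equation}
Assume that $Y_{p-1}\ge1-t$. Give the vertices the masses
$$
f(x_0^{-1})=t,\qquad f(x_k)=\frac{t(t+Y_{k-1})}{1-t},\qquad f(x_k^{-1})=Y_k-Y_{k-1}-f(x_k).
$$
They are positive because $(1-t)(Y_k-Y_{k-1})\ge t(1+Y_{k-1})$. Their sum is $t+Y_{p-1}\ge1$.

Send each mass along all outgoing arrows, multiplying it by their weights. The vertex $x_0^{-1}$ receives at least $t$. The vertex $x_k$ receives $t(t+Y_{k-1}+f(x_k))=f(x_k)$. The vertex $x_k^{-1}$ receives at least
$$
t(1-f(x_k))+t^2Y_k+2(t^2-t^4)\sum_{i=1}^{k-1}(k-i)f(x_i),
$$
which equals $f(x_k^{-1})$ by \eqref{Y} multiplied by $1+t$. No mass decreases, so the total weight of the paths with $r$ arrows does not tend to $0$ as $r\to\infty$. Every vertex can be reached from $x_0^{-1}$. Hence $\Sigma_p(t)=\infty$, and we have the following.

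\begin{thm}
\label{lower}
If the number $Y_{p-1}$ defined by \eqref{Y} is at least $1-t$, then $\omega_p\ge1/t$. In particular, $\omega_p>\xi_p$ for all $p\ge3$.
\end{thm}

To see the second statement, drop the sum in \eqref{Y}. The solution is then $(1-t)^{-k}-1$, which equals $1-t$ for $k=p-1$ and $t=1/\xi_p$. The sum is positive for $k\ge2$. So for $p\ge3$ we have $Y_{p-1}>1-t$ at $t=1/\xi_p$, and by continuity also at some smaller $t$.

\section{Words representing distinct elements of $F(p)$}
\label{dist}

The sharp lower bound needs a different set of words. Call a word \emph{admissible} if it is closed, has no letters $x_0^{\pm1}$, and has no subwords of types 1--3. Suffixes of admissible words are admissible.

We will use the following observation about diagrams.
\begin{itemize}
\item[$(*)$] An edge with number at least $p$ is still on the bottom path, with the same number, after a Dyck word has been read.
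\end{itemize}
Indeed, after a prefix of exponent sum $m\ge0$ its number has grown by $m(p-1)$. A positive letter uses an edge with number at most $p-1$. A negative letter is read only when $m\ge1$, and it uses edges with numbers at most $2p-2$.

Call an edge \emph{leading} if it is the leftmost top edge of a cell.

\begin{lem}
\label{lead}
Let $w_1w_2$ be admissible, and let the last letter of $w_1$ have subscript at least $m\ge1$. Let $e$ be the edge with number $m$ after $w_1$ has been read. If $e$ is leading, then $w_2$ begins with $ux_m^\ve$, where all subscripts in $u$ exceed $m$, and $e$ is a top edge of the cell of this letter $x_m^\ve$.
\end{lem}

\begin{proof}
Letters with subscripts greater than $m$ affect neither $e$ nor its number. So $w_2$ has a letter with subscript $i\le m$. Take the first one and suppose that $i<m$.

If this letter is $x_i^{-1}$, then $e$ is a top edge of its cell but not the leftmost one, a contradiction. If it is $x_i$, let $x_k^{-1}$ be the matching letter. The letter before $x_i$ has subscript at least $m$, and there are no subwords of type 2. So $k\ge m$. By $(*)$, the edge $e$ has number $m+p-1$ when $x_k^{-1}$ is read. Since $k<m+p-1\le k+p-1$, it is a top edge of this cell but not the leftmost one. This is again a contradiction.
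\end{proof}

\begin{lem}
\label{nodip}
The diagram of an admissible word has no dipoles.
\end{lem}

\begin{proof}
Let the upper cell of a dipole belong to a letter $x_m^\ve$. Its leftmost bottom edge is leading. By Lemma \ref{lead}, the two cells come from the ends of a subword $x_m^\ve ux_m^{-\ve}$ in which all subscripts of $u$ exceed $m$. If $\ve=-1$, this subword is of type 3. If $\ve=1$, then $u$ is empty, since its first letter would use a bottom edge of the upper cell. So the subword is of type 1.
\end{proof}

Suppose now that two different admissible words $w$, $w'$ are equal in $F(p)$. Remove their longest common prefix. By Lemmas \ref{kil} and \ref{nodip} they have the same diagram, so both are nonempty. Their first letters have different subscripts, since an initial edge cannot be a top edge of cells of both signs. Say $w$ begins with $x_i^\ve$ and $w'$ begins with a letter of greater subscript.

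The initial edge $i$ is leading. By Lemma \ref{lead}, $w'$ begins with $ux_i^\ve$, where $u$ is nonempty and its least subscript $l$ exceeds $i$. Thus the initial edge $l$ is also leading. This forces $\ve=1$, since otherwise it would be a top edge of the first cell of $w$ other than the leftmost one. So
$$
w=x_ivx_k^{-1}\cdots,\qquad w'=ux_iv'x_{k'}^{-1}\cdots,
$$
with Dyck words $v$, $v'$.

In $w$, the initial edge $l$ has number $l+p-1$ when $x_k^{-1}$ is read. As this edge is leading, $k<l$. Since $w'$ has no subwords of type 2, we have $k'\ge l$.

Let $e$ be the edge with number $k+p-1\ge p$ just after the displayed letter $x_i$ has been read. It is the same edge of the diagram for both words. Indeed, if $k\le i$, it is a specified bottom edge of the cell below the initial edge $i$, and if $i<k<l$, it is the initial edge $k$. By $(*)$ applied to $w$, the edge $e$ is the rightmost top edge of a cell. By $(*)$ applied to $w'$, it is a top edge of a cell but not the rightmost one, because $k'<k+p-1<k'+p-1$. This contradiction proves the following.

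\begin{thm}
\label{inj}
Different admissible words represent different elements of $F(p)$.
\end{thm}

\section{Generating functions for blocks}
\label{blocks}

A \emph{block} is a word $x_j^{-1}v$ without subwords of type 2, where $v$ is a Dyck word. A product of blocks is closed, and it determines its factors by \eqref{fact}. It has no subwords of type 2, because the first letter of each block is unmatched.

Blocks correspond to labelled plane trees in which every vertex has zero or two children. The block $x_j^{-1}$ is a single vertex labelled $j$. The block $x_j^{-1}x_iv'x_k^{-1}v''$ has a root labelled $j$, whose left and right subtrees are the trees of $x_i^{-1}v'$ and $x_k^{-1}v''$. Letters correspond to vertices, and positive letters to left children. The absence of subwords of type 2 means exactly that \emph{no vertex has a label greater than the labels of both its children}.

Let $c_n$ be the number of trees satisfying this condition whose vertices are labelled bijectively by $1,\dots,n$. Let $a_n$ count those in which the label $1$ is on a left child, and let $b_n=c_n-a_n$. Write $A(z)$, $B(z)$ and $C(z)=A(z)+B(z)$ for the exponential generating functions.

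\begin{lem}
\label{egf}
The radius of convergence of $C$ exceeds $\tau$, and $\varphi(C(z))=z$ for all $z\ge0$ below this radius. Moreover,
$$
C(\tau)=1,\qquad A'(\tau)=\frac\tau{1-\tau},\qquad B'(\tau)=\frac{2-\tau}{1-\tau},\qquad C'(\tau)=\frac2{1-\tau}.
$$
\end{lem}

\begin{proof}
Since $c_n\le2^nn!$, the series converges for small $z>0$. For such $z$, the number $C(z)$ is the total volume, over all shapes of trees, of the labellings by real numbers in $[0,z]$ that satisfy the condition. Let $G(y)$ be the part of this volume in which the root has label at most $y$. Splitting at the root gives
$$
G'(y)=1+C(z)^2-G(y)^2,\qquad G(0)=0,\qquad G(z)=C(z).
$$
Hence $z=\varphi(C(z))$, and this identity extends analytically.

We have $\varphi'(g)=(1-g\varphi(g))/(1+g^2)$. This is positive on $[0,1]$, because there $g\varphi(g)\le\ln(1+\sqrt2)<1$. So $\varphi$ has an analytic inverse near $[0,\tau]$, which continues $C$. By Pringsheim's theorem, the radius of convergence of $C$ exceeds $\tau$. Also $C(\tau)=1$ and $C'(\tau)=1/\varphi'(1)=2/(1-\tau)$.

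By reflection, the label $1$ is on a left child as often as on a right child. So $b_n-a_n$ counts the trees with $1$ at the root. The condition at such a root holds automatically, whence $B'-A'=1+C^2$. This gives the remaining values.
\end{proof}

Fix a closed interval $I$ of positive numbers below the radius of convergence, with $\tau$ in its interior. From now on $p$ is large and
$$
t=z/p,\qquad z\in I.
$$
The constants in $O$-estimates do not depend on $p$, $z$ or the index $i$.

Call a block \emph{simple} if its subscripts are distinct and nonzero. Its \emph{least letter} is the letter with the least subscript. For $1\le i<p$, let $\alpha_i$ and $\beta_i$ be the weights of the sets of simple blocks with least letter $x_i$ and $x_i^{-1}$, respectively. The condition on a tree depends only on the relative order of its labels. Therefore
$$
\alpha_i=\sum_na_n\binom{p-1-i}{n-1}t^n,\qquad\beta_i=\sum_nb_n\binom{p-1-i}{n-1}t^n.
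$$
In particular, $\alpha_i\le tA'(z)$ and $\beta_i\ge t$.

\begin{lem}
\label{est}
We have
\begin{gather*}
\alpha_i=t\bigl(A'(z)+O(i/p)\bigr),\qquad\beta_i=t\bigl(B'(z)+O(i/p)\bigr),\\
\sum_{i=1}^{p-1}(\alpha_i+\beta_i)=C(z)+O(1/p).
\end{gather*}
The set of blocks that are not simple has weight $O(1/p)$.
\end{lem}

\begin{proof}
For $0\le r\le p$ and $m\ge0$,
$$
\frac{p^m}{m!}\left(1-\frac{m(r+m)}p\right)\le\binom{p-r}m\le\frac{p^m}{m!}.
$$
The series $\sum n^3c_nz^n/n!$ is bounded on $I$, and $\sum_i(\alpha_i+\beta_i)=\sum_nc_n\binom{p-1}nt^n$. The three formulas follow.

It remains to show that the set of all blocks has weight at most $C(z)+O(1/p)$. Put $N=1+\max_IC^2/2$ and $g=C(z+Nt)$. For large $p$ we have $t(p+g^2/2)\le z+Nt=\varphi(g)$. Define $G_0=0$ and $G_{j+1}=G_j+t(1+g^2-G_j^2)$. By Lemma \ref{euler}, $G_0\le\dots\le G_p\le g$. Hence
$$
t(1+G_p^2-G_j^2)\le G_{j+1}-G_j.
$$
By induction on the height of the trees, the blocks with root labelled $j$ have weight at most $G_{j+1}-G_j$. So the total weight is at most $g=C(z)+O(1/p)$.
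\end{proof}

\section{Asymptotics of the growth rates of $F(p)$}
\label{asym}

We now count products of blocks without subwords of type 3. While reading such a product we keep a set $S\subseteq\{1,\dots,p-1\}$ of subscripts $i$ for which a letter $x_i$ could complete such a subword. Both bounds will come from a function of $S$ that has product form.

Let $K\ge0$ be a constant and $\lambda=1-K/p$, where $p\ge2K$. Suppose we are given numbers
$$
V_0\ge t,\qquad0\le\tilde\alpha_i\le\alpha_i,\qquad t\le\tilde\beta_i\le\beta_i\qquad(1\le i<p).
$$
Define $\theta_i\in(0,1]$ and $V_i$ successively by
\begin{equation}\label{rec}
V_i=V_{i-1}+\tilde\alpha_i+\theta_i\tilde\beta_i=\frac{\lambda V_{i-1}}{\theta_i}+\tilde\beta_i.
\end{equation}
There is a unique solution. Indeed, the middle expression increases with $\theta_i$, the last one decreases from $+\infty$, and at $\theta_i=1$ the last does not exceed the middle. Put
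$$
h(S)=\prod_{i\in S}\theta_i.
$$
Write $S_{<i}$ and $S_{>i}$ for the parts of $S$ below and above $i$. Let $[i\notin S]$ be $1$ if $i\notin S$ and $0$ otherwise.

\begin{lem}
\label{prod}
\begin{enumerate}
\item[(a)] For every $S$,
$$
\lambda^{|S|}V_0+\sum_{i=1}^{p-1}\lambda^{|S_{>i}|}h(S_{<i})\bigl([i\notin S]\tilde\alpha_i+\theta_i\tilde\beta_i\bigr)=V_{p-1}h(S).
$$
\item[(b)] We have $\theta_i\ge1/(2+2A'(z))$ and $\theta_i\ge1-L/i$, where $L=K+e^{2K}\max_IA'$.
\item[(c)] If $V_0=O(1/p)$, and $\alpha_i-\tilde\alpha_i$ and $\beta_i-\tilde\beta_i$ are $O(p^{-2}\ln(p/i))$, then
\begin{equation}\label{V}
V_{p-1}=C(z)-t\,\frac{A'(z)B'(z)}{C'(z)}\ln p+O(1/p).
\end{equation}
\end{enumerate}
\end{lem}

\begin{proof}
(a) Let $U_m$ be the left side with $S$ replaced by $S_{<m+1}$ and the sum restricted to $i\le m$. Then $U_0=V_0$ and
$$
U_m=\begin{cases}U_{m-1}+h(S_{<m})(\tilde\alpha_m+\theta_m\tilde\beta_m),&m\notin S,\\ \lambda U_{m-1}+h(S_{<m})\theta_m\tilde\beta_m,&m\in S.\end{cases}
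$$
The two expressions in \eqref{rec} give $U_m=V_mh(S_{<m+1})$ by induction.

(b) The sequence $V_i$ increases, so $V_{i-1}\ge t$. By \eqref{rec},
$$
\theta_i=\frac{\lambda V_{i-1}}{V_i-\tilde\beta_i}\ge\frac{\lambda V_{i-1}}{V_{i-1}+\tilde\alpha_i}\ge\frac1{2+2A'(z)}.
$$
Also $V_i\ge\lambda V_{i-1}+t$ and $\lambda^p\ge e^{-2K}$. This gives the first formula below, and the second is a rearrangement of \eqref{rec}:
\begin{equation}\label{theta}
V_i\ge e^{-2K}it,\qquad1-\theta_i=\frac{\tilde\alpha_i}{V_i}+\frac Kp\cdot\frac{V_{i-1}}{V_i}.
\end{equation}
Hence $1-\theta_i\le L/i$.

(c) Since $\sum_{i<p}\ln(p/i)\le p$, summing \eqref{rec} gives
\begin{equation}\label{sum}
V_i=\sum_{j=1}^i(\alpha_j+\beta_j)-\sum_{j=1}^i(1-\theta_j)\beta_j+O(1/p).
\end{equation}
By (b), Lemma \ref{est} and the inequality $\ln(p/i)\le p/i$,
$$
V_i=it\left(C'(z)+O\Bigl(\frac ip+\frac{\ln2i}i\Bigr)\right),\qquad\tilde\alpha_i=t\left(A'(z)+O\Bigl(\frac ip+\frac1i\Bigr)\right).
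$$
Using both parts of \eqref{theta}, we obtain
$$
1-\theta_i=\frac{A'(z)}{iC'(z)}+O\Bigl(\frac1p+\frac{\ln2i}{i^2}\Bigr).
$$
The error terms have a bounded sum over $i<p$. Substituting this and Lemma \ref{est} into \eqref{sum} with $i=p-1$ gives \eqref{V}.
\end{proof}

Let us find where the right side of \eqref{V} passes through $1$. Put $\kappa=(2-\tau)/4$, fix a real number $\rho$, and let
\begin{equation}\label{t}
1/t=p/\tau-\kappa\ln p+\rho.
\end{equation}
Then $z=\tau+\tau^2(\kappa\ln p-\rho)/p+o(1/p)$, which lies in $I$ for large $p$. By Lemma \ref{egf},
\begin{align*}
C(z)&=1+\frac{2\tau^2}{1-\tau}\cdot\frac{\kappa\ln p-\rho}p+o(1/p),\\
t\,\frac{A'(z)B'(z)}{C'(z)}\ln p&=\frac{\tau^2(2-\tau)}{2(1-\tau)}\cdot\frac{\ln p}p+o(1/p).
\end{align*}
The logarithmic terms cancel, and the constant in the error term of \eqref{V} does not depend on $\rho$. So whenever \eqref{V} holds, we have the following.
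\begin{itemize}
\item[$(**)$] There is a constant $\rho_0$ such that, for all large $p$, we have $V_{p-1}<1$ if $\rho=\rho_0$ and $V_{p-1}>1$ if $\rho=-\rho_0$.
\end{itemize}

\begin{lem}
\label{asup}
$\omega_p\le p/\tau-\kappa\ln p+O(1)$.
\end{lem}

\begin{proof}
Take $K=0$, $\tilde\alpha_i=\alpha_i$ and $\tilde\beta_i=\beta_i$. Let $V_0$ be the weight of the set of blocks that are not simple. This set contains $x_0^{-1}$, so $V_0\ge t$. By Lemmas \ref{est} and \ref{prod}(c), formula \eqref{V} holds. Choose $t$ by \eqref{t} with $\rho=\rho_0$, so that $V_{p-1}<1$.

A word of $\CC$ is a Dyck word $v_0$ followed by a sequence of blocks. The possible words $v_0$ have finite weight, since $x_0^{-1}v_0$ is a block. Read the blocks in turn, starting with $S=\varnothing$, and replace $S$ by
\begin{itemize}
\item $\varnothing$ after a block that is not simple;
\item $S_{<i}$ after a simple block with least letter $x_i$;
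\item $S_{<i}\cup\{i\}$ after a simple block with least letter $x_i^{-1}$.
\end{itemize}
If $i\in S$, then the word read so far ends with $x_i^{-1}u$, where all subscripts in $u$ exceed $i$. So the next block cannot be a simple block with least letter $x_i$, as this would give a subword of type 3.

Consider all sequences of $r$ blocks that obey this one restriction. Let $w$ be the product of such a sequence and $S$ its final set. By Lemma \ref{prod}(a) and induction on $r$, the sum of $t^{|w|}h(S)$ over these sequences is $V_{p-1}^r$. Since $h(S)\ge\theta_1\cdots\theta_{p-1}>0$, we get $\CC(t)<\infty$. Now Lemma \ref{cut} gives $\omega_p\le1/t$.
\end{proof}

\begin{lem}
\label{aslow}
$\omega_{p+1}\ge p/\tau-\kappa\ln p-O(1)$.
\end{lem}

\begin{proof}
For a word $w$, let $S(w)$ be the set of all $i\ge1$ such that $w$ ends with $x_i^{-1}u$, where all subscripts in $u$ exceed $i$. We build words block by block, starting from the empty word. A block is \emph{allowed} after $w$ in two cases:
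\begin{itemize}
\item it is $x_0^{-1}$;
\item it is simple, and none of its letters has subscript in $S(w)$, except possibly the least letter if that letter is negative.
\end{itemize}

The resulting words are closed and have no subwords of type 2. They have no positive letter $x_0$. They have no subwords $x_ix_i^{-1}$, since these would lie within one simple block. Suppose that one of them has a subword $x_i^{-1}ux_i$ in which all subscripts of $u$ exceed $i$. The two end letters lie in different blocks. So $i\in S(w)$, where $w$ is the word preceding the block of $x_i$, and that block is not allowed.

Hence raising all subscripts by $1$ turns our words into admissible words for $F(p+1)$. By Theorem \ref{inj}, if our set of words has infinite weight, then $\omega_{p+1}\ge1/t$.

Put $K=\max_{z\in I}2z(1+A'(z))C''(z)$. Let $L$ be as in Lemma \ref{prod}(b), and let $\mu_j=\max(0,1-L/j)$. For a set $T$ of subscripts define
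$$
\alpha_i(T)=\sum_Ra_{|R|+1}t^{|R|+1}\prod_{j\in R}\mu_j,\qquad\beta_i(T)=\sum_Rb_{|R|+1}t^{|R|+1}\prod_{j\in R}\mu_j,
$$
where $R$ runs over the subsets of $\{i+1,\dots,p-1\}\setminus T$. The term $R=\varnothing$ shows that $\beta_i(T)\ge t$. Apply \eqref{rec} with
$$
V_0=t,\qquad\tilde\alpha_i=\alpha_i(\varnothing),\qquad\tilde\beta_i=\beta_i(\varnothing).
$$
By Lemma \ref{prod}(b), $\theta_j\ge\mu_j$ for all $j$.

The simple blocks with least subscript $i$ that contain a given subscript $j>i$ have weight at most
\begin{equation}\label{two}
\sum_{n\ge2}c_n\binom p{n-2}t^n\le t^2C''(z).
\end{equation}
So $\alpha_i-\tilde\alpha_i$ and $\beta_i-\tilde\beta_i$ are at most
$$
t^2C''(z)\sum_{j=i+1}^{p-1}\frac Lj=O\bigl(p^{-2}\ln(p/i)\bigr).
$$
Thus \eqref{V} holds. Choose $t$ by \eqref{t} with $\rho=-\rho_0$, so that $V_{p-1}>1$.

Fix a word $w$, let $S=S(w)$, and put
$$
Q_i(T)=[i\notin S]\,\alpha_i(T)+\theta_i\beta_i(T)\ge\theta_it.
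$$
By \eqref{two}, adding one element to $T$ decreases $Q_i(T)$ by at most $t^2C''(z)$. By Lemma \ref{prod}(b) and the choice of $K$, this is at most $(K/p)\theta_it\le(1-\lambda)Q_i(T)$. Only elements greater than $i$ have any effect. Therefore
$$
Q_i(S)\ge\lambda^{|S_{>i}|}Q_i(\varnothing).
$$

Let $u$ be a simple block with least subscript $i$, and let $R$ be the set of its other subscripts. Then $S(wu)\subseteq S_{<i}\cup\{i\}\cup R$, and $i\notin S(wu)$ if the least letter of $u$ is positive. Also $S(wx_0^{-1})=\varnothing$. Using $\mu_j\le\theta_j\le1$ and then Lemma \ref{prod}(a), we get
$$
\sum_{u\text{ allowed after }w}t^{|u|}h(S(wu))\ge t+\sum_{i=1}^{p-1}h(S_{<i})Q_i(S)\ge V_{p-1}h(S).
$$
Since $h\le1$, our words with $r$ blocks have weight at least $V_{p-1}^r\ge1$ for every $r$. So the total weight is infinite.
\end{proof}

Replacing $p$ by $p+1$ changes $p/\tau-\kappa\ln p$ by a bounded amount. Lemmas \ref{asup} and \ref{aslow} therefore give the main result.

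\begin{thm}
\label{main}
Let $\tau=\ln(1+\sqrt2)/\sqrt2$. The growth rate of $F(p)$ in the generators $x_0,\dots,x_{p-1}$ satisfies
$$
\omega_p=\frac p\tau-\frac{2-\tau}4\ln p+O(1),\qquad p\to\infty.
$$
\end{thm}

In particular, $\omega_p/(2p-1)$ tends to $1/(2\tau)=0.8022\ldots$, whereas $\xi_p/(2p-1)$ tends to $0.7213\ldots$ For small $p$, take $t=0.2436$ and $t=0.1792$ in Theorem \ref{lower}. Then $Y_2=0.7571\ldots$ and $Y_3=0.8220\ldots$, respectively. Together with the proof of Corollary \ref{const}, this gives
\begin{gather*}
4.10<\omega_3<4.24\qquad(\xi_3=4.079\ldots),\\
5.58<\omega_4<5.85\qquad(\xi_4=5.530\ldots).
\end{gather*}

We leave open the exact value of $\omega_p$ for $p\ge3$, and whether the bounded term in Theorem \ref{main} has a limit.

\begin{thebibliography}{99}

\bibitem{AK} A. V. Anisimov and D. E. Knuth, \emph{Inhomogeneous sorting}, Internat. J. Comput. Inform. Sci. 8 (1979), 255--260.

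\bibitem{BB} J. M. Belk and K. S. Brown, \emph{Forest diagrams for elements of Thompson's group $F$}, Internat. J. Algebra Comput. 15 (2005), 815--850.

\bibitem{Br} K. S. Brown, \emph{Finiteness properties of groups}, J. Pure Appl. Algebra 44 (1987), 45--75.

\bibitem{Bu} J. Burillo, \emph{Growth of positive words in Thompson's group $F$}, Comm. Algebra 32 (2004), 3087--3094.

\bibitem{BG} J. Burillo and V. Guba, \emph{Growth of positive words and lower bounds of the growth rate for Thompson's groups $F(p)$}, arXiv:math/0511474.

\bibitem{CFP} J. W. Cannon, W. J. Floyd and W. R. Parry, \emph{Introductory notes on Richard Thompson's groups}, Enseign. Math. 42 (1996), 215--256.

\bibitem{EFR} M. Elder, \'E. Fusy and A. Rechnitzer, \emph{Counting elements and geodesics in Thompson's group $F$}, J. Algebra 324 (2010), 102--121.

\bibitem{Fo} S. B. Fordham, \emph{Minimal length elements of Thompson's group $F$}, Geom. Dedicata 99 (2003), 179--220.

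\bibitem{FC} S. B. Fordham and S. Cleary, \emph{Minimal length elements of Thompson's groups $F(p)$}, Geom. Dedicata 141 (2009), 163--180.

\bibitem{GR} M. G\'omez Reynolds, \emph{Forest diagrams and lengths for the generalised Thompson's group $F(n)$}, arXiv:2605.06739.

\bibitem{Gu} V. S. Guba, \emph{On the properties of the Cayley graph of Richard Thompson's group $F$}, Internat. J. Algebra Comput. 14 (2004), 677--702.

\bibitem{GS1} V. S. Guba and M. V. Sapir, \emph{Diagram groups}, Mem. Amer. Math. Soc. 130 (1997), no.~620.

\bibitem{GS2} V. S. Guba and M. V. Sapir, \emph{The Dehn function and a regular set of normal forms for R. Thompson's group $F$}, J. Austral. Math. Soc. Ser. A 62 (1997), 315--328.

\bibitem{HW} J. M. Hammersley and D. J. A. Welsh, \emph{Further results on the rate of convergence to the connective constant of the hypercubical lattice}, Quart. J. Math. Oxford 13 (1962), 108--110.

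\end{thebibliography}

\end{document}
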